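# The spectral radius of a randomly permuted matrix: a proof of the Bordenave–Qiu–Zhang conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be a deterministic bistochastic matrix and $P$ a uniform random permutation matrix. Bordenave, Qiu and Zhang conjectured that, for sparse $Q$ without large entries, the second eigenvalue of $PQ$ is asymptotic in modulus to the normalized Hilbert–Schmidt norm of $Q$. We prove this, and we remove the sparsity assumption from both the upper and the lower bound. As a consequence, a uniform random $d$-regular digraph on $n$ vertices has $|\lambda_2|=(1+O(n^{-c}))\sqrt{d(1-d/n)}$ with high probability, for every $2\le d\le n-2$. The proof uses exchangeability to turn principal minors into a martingale.

## 1. Introduction

Throughout, $P$ is a uniform permutation matrix and $J$ is the all-ones matrix. We write $\|\cdot\|$ for the Frobenius or Euclidean norm and $\|\cdot\|_{op}$ for the operator norm. Eigenvalues are ordered by decreasing modulus.

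### Previous results

Let $Q$ be an $n\times n$ bistochastic matrix. Put $\varrho=\|Q\|/\sqrt n$, and let $d$ be the largest number of nonzero entries in a row of $Q^TQ$. Suppose that all entries of $Q$ outside $n^{1-\delta}$ exceptional columns are at most $\varrho$. Bordenave, Qiu and Zhang [BQZ] proved that, with high probability,
$$|\lambda_2(PQ)|\le\big(1+C\log d/\sqrt{\log n}\big)\varrho .$$

**Conjecture** [BQZ, §1.1]. *If moreover $d=\exp(o(\sqrt{\log n}))$, then for every $\varepsilon>0$ we have $|\lambda_2(PQ)|\ge(1-\varepsilon)\varrho$ with probability tending to one.*

There is no deterministic bound of this kind, since all nontrivial eigenvalues of a de Bruijn digraph vanish. The best results for particular models are as follows.

* **Regular digraphs, upper bounds.** The sharp bound is due to Coste [Co] for fixed degree $d$, and to [BQZ] for $d=\exp(o(\sqrt{\log n}))$. For larger $d$ the best bound I know is $O(\sqrt d)$ [TY, Z]. Coste, Lambert and Zhu [CLZ] obtained the sharp constant for sums of $d=n^{o(1)}$ independent permutations.
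* **Regular digraphs, lower bounds.** The sharp constant follows from the circular law when $d\to\infty$ [Ck, LLTTY], and from He and Huang's oriented Kesten–McKay law when $d$ is fixed [HH]. Coste and Zhu [CZ] treated sparse directed Erdős–Rényi graphs.
* **The directed configuration model.** Bordenave and Zhu [BZ] proved the sharp lower bound when the maximum degree $\Delta$ satisfies $\log\Delta=o(\log n/\log\log n)$, under an additional third-moment condition. Their relative error is any $\varepsilon_n\gg\log\Delta\,\log\log n/\log n$. They note that their method adapts to weighted sums of independent permutations, and they leave the model $PQ$ open.

### New results

Let $Q$ be a complex $n\times n$ matrix with equal row sums. Put
$$A=(I-J/n)\,Q\,(I-J/n),\qquad \sigma=\|A\|/\sqrt n .$$
Passing to the quotient by the constant vectors shows that the eigenvalues of $PQ$ are the common row sum and the $n-1$ eigenvalues of $PA$ on the vectors of sum zero. Let $\rho$ be the largest modulus of the latter. If $Q$ is nonnegative, then $\rho=|\lambda_2(PQ)|$.

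**Theorem 1.** *Fix $\delta>0$ and $\theta\in(0,1]$. There are $c_0=c_0(\delta)>0$ and $c=c(\delta,\theta)>0$ such that the following holds for $n\ge n_0(\delta,\theta)$. Suppose $\tau>0$, $\tau\ge\sigma$, and*
$$\operatorname{Tr}(A^*A)^2\le n^{1+c_0}\tau^4, \tag{H1}$$
$$\sum_{k,l}(|A_{kl}|-\theta\tau)_+^4\le n^{1-\delta}\tau^4. \tag{H2}$$
*If $\theta<1$, put $\varepsilon_+=\varepsilon_-=n^{-c}$. If $\theta=1$, put $\varepsilon_+=(\log n)^{-1/4}$ and $\varepsilon_-=e^{-c\sqrt{\log n}}$. Then:*

1. $\mathbb P(\rho\ge(1+\varepsilon_+)\tau)\le n^{-c}$.
2. *If $Q$ is real and $\tau=\sigma$, then* $\mathbb P(\rho\le(1-\varepsilon_-)\sigma)\le\varepsilon_-$.

**Corollary 2 (the conjecture, without sparsity).** *For each $\delta\in(0,1]$ there are $c_1,c>0$ with the following property. Let $Q$ be a stochastic matrix with column sums at most $n^{c_1}$ and with $\varrho=\|Q\|/\sqrt n\ge n^{-c_1}$. Suppose its entries are at most $\varrho$ outside at most $n^{1-\delta}$ columns. Then, with probability tending to one,*
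$$1-e^{-c\sqrt{\log n}}\le |\lambda_2(PQ)|/\varrho\le 1+(\log n)^{-1/4}.$$

In the setting of the conjecture each row of $Q$ has at most $d$ nonzero entries, so $\varrho\ge d^{-1/2}=n^{-o(1)}$. Thus the conjecture is true. Corollary 2 also extends the eigenvalue bounds of [Co] and [BZ] to $\Delta\le n^{c_1}$, with no third-moment condition and a smaller error in the lower bound (see Section 6).

**Corollary 3 (regular digraphs of every degree).** *There is an absolute $c>0$ such that the following holds for large $n$ and all $2\le d\le n-2$. If $Q$ is uniform among $0/1$ matrices with all row and column sums $d$, then*
$$\mathbb P\left(\left|\frac{|\lambda_2(Q)|}{\sqrt{d(1-d/n)}}-1\right|>n^{-c}\right)\le n^{-c}.$$
*The same holds, with denominator $\sqrt d$, for a sum of any number $d\ge2$ of independent uniform permutation matrices.*

To my knowledge the polynomial error is new even for fixed $d$.

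**Corollary 4.** *Let $Q$ be uniform on the Birkhoff polytope, or let $Q_{kl}=|U_{kl}|^2$ with $U$ Haar unitary. Then $\sqrt n\,|\lambda_2(Q)|\to1$ in probability.*

For the first model, the lower bound follows from Nguyen's circular law [N]. For the second, Berkolaiko [Be] proved $\mathbb E|\lambda_2|\to0$, and the order $n^{-1/2}$ was observed numerically in [ZKSS].

Our exponents are not optimized. For very sparse $Q$, the upper bound of [BQZ] has a better failure probability and, when $\theta=1$, a better error term.

### Method

The starting idea comes from Assiotis, Gunes, Keating and Wei [AGKW], who study joint moments of characteristic polynomials of unitary matrices. They observe that the coefficients of a characteristic polynomial are sums of principal minors, and that permutation invariance makes these minors exchangeable. Conditioning on the exchangeable filtration then makes the normalized coefficients of successive corners a backward martingale.

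We apply this idea with the symmetric group acting on rows only. Let $K$ have all row and column sums one, and write $(PK)_{jl}=K_{\pi(j)l}$. Averaging over the order of the rows outside a set $T\subsetneq[n]$ kills every principal minor that uses two of those rows. What remains is the determinant of a corner:
$$\mathbb E\big[\det\big((I-PK)|_{\mathbf 1^\perp}\big)\,\big|\,\pi|_T\big]=\frac{n}{n-|T|}\det\big((I-PK)_{T\times T}\big). \tag{1}$$

We follow this martingale one row at a time and obtain two tail bounds for $f(z)=\det(I-zPA)$. Take $\sigma=\tau=1$. The first bound says that $f(z)$ is rarely small inside the unit disc, which excludes outliers. The second says that $f(z)$ is polynomially small for real $z$ very close to $1$. These two bounds are incompatible with $f$ being zero-free in a larger disc, and this gives the lower bound.

The use of $f$ to exclude outliers follows Bordenave, Chafaï and García-Zelada [BCG]. The factorization in Lemma 6 is a permutation analogue of the one in [BHNY] for Haar unitaries. Exterior powers are used as in [HPS], and Section 4 uses Wormald's differential equation method [W].

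## 2. Two exact identities

Let $V_m\subset\mathbb C^m$ be the space of vectors of sum zero. Let $\mathcal K_m$ be the set of complex $m\times m$ matrices with all row and column sums one. For $K\in\mathcal K_m$, put
$$\Phi(K)=\det\big((I-PK)|_{V_m}\big),\qquad x(K)=\|K\|^2/m .$$

**Lemma 5.** *Let $B$ be an $m\times m$ matrix with zero row and column sums, and write $\det(I-zPB)=\sum_{k<m}a_kz^k$. The $a_k$ are orthogonal in $L^2$, and*
$$\mathbb E|a_k|^2\le\big(\|B\|^2/(m-1)\big)^k .$$
*Consequently $\mathbb E\Phi(K)=1$ for $K\in\mathcal K_m$. If $x=x(K)<1$, then $\mathbb E|\Phi(K)-1|^2\le x/(1-x)$.*

*Proof.* The sum of the principal $k\times k$ minors of $PB$ is $(-1)^ka_k=\operatorname{Tr}(\wedge^kP\,\wedge^kB)$, where the trace is taken on $\wedge^kV_m$. For $0\le k<m$, these spaces are the hook representations of the symmetric group. They are irreducible and pairwise inequivalent [FH, Proposition 3.12 and Exercise 4.6]. Schur orthogonality gives
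$$\mathbb E\,a_k\overline{a_l}=\mathbf 1_{k=l}\;e_k(s_1^2,\dots,s_{m-1}^2)\Big/\binom{m-1}{k},$$
where the $s_i$ are the singular values of $B|_{V_m}$ and $e_k$ is the elementary symmetric polynomial. Maclaurin's inequality gives the stated bound.

For the last two claims take $B=K-J/m$. Then $a_0=1$ and $\|B\|^2=mx-1$, which is at most $(m-1)x$ when $x\le1$. ∎

Given $K\in\mathcal K_m$ and a *pivot* $(i,j)$, let $v$ be column $j$ and $w$ be row $i$ of $K$, both viewed as column vectors. Put
$$\beta=K_{ij},\qquad b=\frac{m\beta-1}{m-1}.$$
If $\beta\ne1$, put also
$$\lambda=\frac1{1-\beta},\qquad W=\lambda vw^T,$$
and let $K'$ be $K+W$ with row $i$ and column $j$ deleted.

**Lemma 6.** *Let $m\ge3$ and $\beta\ne1$. Then $K'\in\mathcal K_{m-1}$. On the event $\pi(j)=i$,*
$$\Phi(K)=(1-b)\,\Phi(K'),$$
*where $\Phi(K')$ is formed with the rest of $\pi$, which is conditionally uniform.*

*Proof.* Row $k$ of $K'$ has sum $1-v_k+\lambda v_k(1-\beta)=1$, and similarly for columns.

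For $N\in\mathcal K_m$, the matrix $I-N$ has zero row and column sums, so its adjugate is a multiple of $J$. The trace of this adjugate is $\det((I-N)|_{V_m})$. Hence this determinant equals $m$ times any principal minor of $I-N$ of order $m-1$.

Take $N=PK$ and a principal minor containing the index $j$. Schur complementation at the entry $(I-N)_{jj}=1-\beta$ gives
$$\Phi(K)/m=(1-\beta)\,\Phi(K')/(m-1).$$
Finally, $m(1-\beta)/(m-1)=1-b$. ∎

Iterating Lemma 6 and using $\mathbb E\Phi=1$ gives (1) when no pivot entry equals $1$, and in general by continuity.

## 3. One step of the exposure

In Sections 3 and 4, $C$ and the constants in $O(\cdot)$ are absolute. Fix $r\in[0,1)$ and put $h(\zeta)=(|\zeta|-r)_+$. We track four quantities:
$$X=\|K\|^2,\qquad H=\sum_{k,l}h(K_{kl})^4,$$
$$R=\sum_k\|K_{k\cdot}\|^4+\sum_l\|K_{\cdot l}\|^4,\qquad S=\operatorname{Tr}(K^*K)^2 .$$
None of them increases when a row or column is deleted. With $Y=\sum_{k,l}|K_{kl}|^4$, every matrix satisfies
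$$H\le Y\le S,\qquad R\le2S,\qquad \|K\|_{op}^4\le S,\qquad Y\le4X+16H .$$
The last inequality follows by treating the entries with $|K_{kl}|\le2$ and $|K_{kl}|>2$ separately.

Let $2\le\omega\le m^{1/200}$ and $r\le1-2/\omega$. Call $K\in\mathcal K_m$ *tame* if
$$X\le2m,\qquad H\le\omega^{-7}m,\qquad R\le\omega m,\qquad S\le\omega^3m .$$
A tame matrix has $Y\le24m$. Call a pivot

* *small* if $|\beta|\le1/\omega$;
* *medium* if $1/\omega<|\beta|\le r+1/\omega$ and $\|v\|,\|w\|\le\omega^2$;
* *good* if it is small or medium, and *bad* otherwise.

Good pivots have $|\lambda|\le\omega$. Small pivots have $|\lambda|\le2$, $|\lambda-1|\le2|\beta|$ and $|\lambda|r\le1$.

**Lemma 7.** *Let $K$ be tame, let $x=x(K)$, and let $(i,j)$ be uniform in $[m]^2$.*

(a) $\mathbb E[|\beta|^2\mathbf 1_{\rm bad}]\le5/(\omega^3m)$.

(b) *For $F\in\{H,R,S\}$,*
$$\mathbb E[\mathbf 1_{\rm good}F(K')]\le(1+C/m)F(K)+\kappa_F,$$
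*where $\kappa_H=\kappa_R=Cm^{-1/5}$ and $\kappa_S=C\omega^2$.*

(c) *The increment $D=X(K')-X(K)$ satisfies*
$$\mathbb E[\mathbf 1_{\rm good}D]=x^2-2x+O(1/\omega),\qquad \mathbb E[\mathbf 1_{\rm good}D^2]\le C\omega^3 .$$

*Proof.* The vectors $v$ and $w$ are independent, and
$$\mathbb Ev_k=\mathbb Ew_l=\frac1m,\qquad \mathbb E|v_k|^2=\frac{\|K_{k\cdot}\|^2}{m},\qquad \mathbb E|w_l|^2=\frac{\|K_{\cdot l}\|^2}{m}.$$
Also $\mathbb E\|v\|^2=\mathbb E\|w\|^2=x$ and $\mathbb E\|v\|^4+\mathbb E\|w\|^4=R/m$. Since $\mathbb E|\beta|^2=x/m$, the pivot fails to be small with probability at most $2\omega^2/m$.

**(a)** If $|\beta|>r+1/\omega$, then $h(\beta)>1/\omega$, so $|\beta|\le2\omega h(\beta)\le2\omega^2h(\beta)^2$. These pivots contribute at most $4\omega^4H/m^2\le4/(\omega^3m)$. Next, averaging over $j$ first,
$$\mathbb E\big[|\beta|^2\mathbf 1_{\|w\|>\omega^2}\big]=\frac1m\mathbb E\big[\|w\|^2\mathbf 1_{\|w\|>\omega^2}\big]\le\frac{\mathbb E\|w\|^4}{\omega^4m}.$$
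The same holds for $v$. These two bounds sum to at most $1/(\omega^3m)$.

**(b)** Since $F(K')\le F(K+W)$, it suffices to bound $\mathbb E[\mathbf 1_{\rm good}(F(K+W)-F(K))]$ from above. We take gradients with respect to the real inner product $\operatorname{Re}\operatorname{Tr}(G^*W)$.

At any matrix, $\|\nabla F\|\le CS^{3/4}$. Indeed, $\|\nabla H\|\le4(\sum|K_{kl}|^6)^{1/2}$. The row part of $\nabla R$ has norm $4(\sum\|K_{k\cdot}\|^6)^{1/2}$, and the column part is analogous. Finally, $\nabla S=4KK^*K$. In each case we bound an $\ell^6$ norm by the corresponding $\ell^4$ norm.

*Medium pivots.* Here $\|W\|\le\omega^5$. Since $S^{1/4}$ is a norm dominated by $\|\cdot\|$,
$$|F(K+W)-F(K)|\le C(S^{1/4}+\omega^5)^3\omega^5\le C\omega^8m^{3/4}.$$
Their contribution is therefore at most $C\omega^{10}m^{-1/4}\le Cm^{-1/5}$.

*Small pivots: the linear term.* Let $G$ be any fixed matrix with $\|G\|\le C(\omega^3m)^{3/4}$, and put
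$$Z=\sum_{k,l}\overline{G_{kl}}\,v_kw_l=(KG^*K)_{ij}.$$
Then $|\mathbb EZ|=m^{-2}|\sum G_{kl}|\le\|G\|/m$ and $\mathbb E|Z|^2\le S\|G\|^2/m^2$. Moreover $|\lambda\mathbf 1_{\rm small}-1|\le\omega|\beta|$. By Cauchy–Schwarz,
$$|\mathbb E[\mathbf 1_{\rm small}\lambda Z]|\le\frac{\|G\|}{m}\Big(1+\omega\sqrt{2S/m}\Big)\le C\omega^5m^{-1/4}\le Cm^{-1/5}. \tag{2}$$
With $G=\nabla F(K)$, this bounds the term linear in $W$. It remains to bound the remainder on small pivots for each $F$.

*Remainder for $R$.* For vectors $y,y'$,
$$\|y+y'\|^4\le\|y\|^4+4\|y\|^2\operatorname{Re}\langle y,y'\rangle+C\big(\|y\|^2\|y'\|^2+\|y'\|^4\big).$$
Apply this to row $k$ with $y'=\lambda v_kw$. The expected remainder for the rows is at most
$$C\,\mathbb E\sum_k\big(\|K_{k\cdot}\|^2|v_k|^2\|w\|^2+|v_k|^4\|w\|^4\big)\le C\Big(x+\frac Ym\Big)\frac Rm\le\frac{CR}{m}.$$
The columns are treated in the same way.

*Remainder for $S$.* Expand $\operatorname{Tr}((K+W)^*(K+W))^2$. By cyclicity and Cauchy–Schwarz, each term of degree at least two in $W$ has modulus at most $\|K^*W\|^2+\|WK^*\|^2+\|W\|^4$. We have $\mathbb E\|K^*v\|^2=\mathbb E\|w^TK^*\|^2=S/m$. So the expected remainder is at most
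$$CxS/m+C(R/m)^2\le CS/m+C\omega^2 .$$

*Remainder for $H$.* Put $\psi=h^4$. For $\zeta,\zeta'\in\mathbb C$,
$$\psi(\zeta+\zeta')\le\psi(\zeta)+\nabla\psi(\zeta)\cdot\zeta'+8\psi(\zeta')+24|\zeta|^2|\zeta'|^2. \tag{3}$$
If $|\zeta'|\le|\zeta|$, this is Taylor's formula, because the Hessian of $\psi$ at $u$ has norm at most $12|u|^2$. If $|\zeta'|>|\zeta|$, use $h(\zeta+\zeta')\le h(\zeta')+|\zeta|$ and $|\nabla\psi(\zeta)|\le4|\zeta|^3$.

Apply (3) with $\zeta=K_{kl}$ and $\zeta'=W_{kl}$. By Cauchy–Schwarz, the last term contributes at most
$$\frac C{m^2}\sum_{k,l}|K_{kl}|^2\|K_{k\cdot}\|^2\|K_{\cdot l}\|^2\le\frac{CY^{1/2}R}{m^2}\le C\omega m^{-1/2}\le Cm^{-1/5}.$$
For $s,t\ge0$ we have $st\le r^2+h(s)t+sh(t)$. Since $|\lambda|r^2\le r$ on small pivots, it follows that
$$h(W_{kl})\le2h(v_k)|w_l|+2|v_k|h(w_l).$$
Thus the terms $8\psi(W_{kl})$ contribute at most $C(H/m)(Y/m)\le CH/m$. This proves (b).

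**(c)** Row $i$ and column $j$ of $K+W$ are $\lambda w$ and $\lambda v$. Hence
$$D=2\operatorname{Re}(\lambda Z)+|\lambda|^2U,\qquad U=\|v\|^2\|w\|^2-\|v\|^2-\|w\|^2+|\beta|^2,$$
where $Z$ is defined as above with $G=K$.

On medium pivots $|Z|\le\|K\|_{op}\,\omega^4$, so $|D|\le C\omega^6m^{1/4}$. They contribute $O(\omega^{14}m^{-1/2})=O(1/\omega)$ to both moments.

For small pivots, use (2), the estimate $|\lambda|^2=1+O(1/\omega)$, and
$$\mathbb EU=x^2-2x+x/m,\qquad \mathbb E|U|\le C,\qquad \mathbb EU^2\le C\omega^2,\qquad \mathbb E|Z|^2\le2\omega^3 .$$
Restricting $\mathbb EU$ to small pivots changes it by at most $C\omega^2m^{-1/2}$, by Cauchy–Schwarz. Both claims follow. ∎

## 4. Tail bounds for the determinant

**Proposition 8.** *For each $\delta\in(0,1/10]$ there is $\gamma\in(0,\delta)$ such that the following holds for large $n$. Let $0\le r\le1-n^{-\gamma}$, and let $K\in\mathcal K_n$ satisfy*
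$$x(K)\le1-n^{-\gamma/2},\qquad H(K)\le n^{1-\delta},\qquad S(K)\le n^{1+\gamma}.$$
*Put $\Gamma=-\log(1-x(K))$. Then for all $t,q>0$,*
$$\mathbb P(|\Phi(K)|\le t)\le n^{-\gamma/4}+(2t)^q\exp\Big(q+4\Big(\frac2{1-r}\Big)^q(\Gamma+1)\Big). \tag{4}$$
*If $K$ is real, then also*
$$\mathbb P(|\Phi(K)|\ge t)\le n^{-\gamma/4}+3t^{-1/2}e^{-\Gamma/12}. \tag{5}$$

*Proof.* Put
$$\omega=n^{\delta/100},\qquad \Lambda=n^\gamma,\qquad m_0=\lceil n/\Lambda\rceil .$$
We take $\gamma/\delta$ to be a sufficiently small absolute constant. Then $\omega$ dominates each of the fixed powers of $\Lambda$ that occur below, and Lemma 7 applies for $m_0\le m\le n$.

Set $K_n=K$, and let $m$ decrease from $n$ to $m_0+1$. If $K_m$ is defined and tame, we *perform step $m$*: choose an unexposed column $j$ uniformly and independently, and reveal $i=\pi(j)$. If this pivot is good, set $K_{m-1}=K_m'$. The process stops at a bad pivot or at a matrix that is not tame.

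Let $\mathcal F_m$ be the history before step $m$. Given $\mathcal F_m$, the unexposed part of $\pi$ is uniform, and hence so is the pivot.

**Step 1: bad pivots.** Bad pivots have $|\beta|>1/\omega$. By Lemma 7(a), the probability of ever meeting one is at most $\sum_{m_0<m\le n}5/(\omega m)\le5\log n/\omega$.

**Step 2: control of $H,R,S$.** Let $F$ be one of these. Put $F_m=F(K_m)$ if $K_m$ is defined, and $F_m=0$ otherwise. Lemma 7(b) gives
$$\mathbb E[F_{m-1}\mid\mathcal F_m]\le(1+C/m)F_m+\kappa,$$
with $\kappa=Cm_0^{-1/5}$ for $H$ and $R$, and $\kappa=C\omega^2$ for $S$. Therefore
$$F_m\prod_{m_0<p\le m}(1+C/p)+\Lambda^C\kappa\,(m-m_0)$$
is a nonnegative supermartingale as $m$ decreases, because the product lies in $[1,\Lambda^C]$. The maximal inequality gives
$$\mathbb P\big(\max_mF_m\ge y\big)\le\Lambda^C(F_n+\kappa n)/y .$$

For $H,R,S$ respectively, $F_n+\kappa n$ is at most $Cn\omega^{-100}$, $Cn\Lambda$ and $Cn\omega^2$. The tameness thresholds are at least $\omega^{-7}m_0$, $\omega m_0$ and $\omega^3m_0$. So the probability that one of these thresholds is ever exceeded is at most $C\Lambda^{C+2}/\omega$.

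**Step 3: control of $x_m=x(K_m)$.** At a good step, $x_{m-1}-x_m=(D_m+x_m)/(m-1)$, where $D_m=X(K_{m-1})-X(K_m)$. Consider the martingale differences
$$\frac{\mathbf 1_{\rm good}D_m-\mathbb E[\mathbf 1_{\rm good}D_m\mid\mathcal F_m]}{m-1},$$
set to zero at steps that are not performed. By Lemma 7(c), their variances sum to at most $C\omega^3/m_0$. By Doob's inequality, all their partial sums have modulus at most $1/\omega$, except with probability $C\omega^5/m_0$. Outside this exceptional event, whenever $K_m$ is defined,
$$x_m=x_n+\sum_{m<p\le n}\frac{x_p^2-x_p}{p-1}+O\Big(\frac{\log n}{\omega}\Big). \tag{6}$$

Note that $x_n\ge1/n$. Put
$$\xi_m=\frac m{m+\alpha},\qquad \alpha=\frac{n(1-x_n)}{x_n}\ge n\Lambda^{-1/2}.$$
Then $\xi_n=x_n$. As a function of $m$, we have $\xi'=\xi(1-\xi)/m$ and $|\xi''|\le2/m^2$. Thus $\xi$ satisfies (6) with error $O(1/m_0)$.

Every $x_p$ in the sum in (6) lies in $[0,2]$, where $x^2-x$ is $3$-Lipschitz. The discrete Gronwall inequality gives
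$$|x_m-\xi_m|\le C\Lambda^3\log n/\omega\le1/\Lambda. \tag{7}$$
In particular $X(K_m)\le2m$. Combining Steps 1–3, with probability at least $1-1/\Lambda$ the process reaches $K_{m_0}$ and (7) holds throughout.

**Step 4: the product formula.** On this event, $x_{m_0}\le m_0/\alpha+1/\Lambda\le3\Lambda^{-1/2}$. By Lemma 5, conditionally on $\mathcal F_{m_0}$, we have $|\Phi(K_{m_0})-1|\le1/2$ except with probability $C\Lambda^{-1/2}$. Let $\Omega$ be the event that all of this occurs. Then $\mathbb P(\Omega^c)\le n^{-\gamma/4}$.

Let $b_m$ be the value of $b$ at step $m$ if that step is performed and good, and let $b_m=0$ otherwise. We always have
$$|b_m|\le r+2/\omega\le s:=(1+r)/2 .$$
By Lemma 6, on $\Omega$,
$$\tfrac12\prod_m|1-b_m|\le|\Phi(K)|\le\tfrac32\prod_m|1-b_m|. \tag{8}$$

Put $\mu_m=\mathbb E[b_m\mid\mathcal F_m]$ and $\nu_m=\mathbb E[|b_m|^2\mid\mathcal F_m]$. Over all pivots, $b$ has mean zero and second absolute moment $(mx_m-1)/(m-1)^2$. On bad pivots, $|b|\le3|\beta|\le3\omega|\beta|^2$. So at a performed step, Lemma 7(a) gives
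$$|\mu_m|\le\frac C{\omega^2m},\qquad \nu_m=\frac{x_m+O(\omega^{-3})}{m}.$$
By (7), on $\Omega$,
$$\sum_m\nu_m=\sum_{m_0<m\le n}\frac1{m+\alpha}+o(1)=\log\frac{n+\alpha}{\alpha}+o(1)=\Gamma+o(1),$$
uniformly in $K$. Hence on $\Omega$, for large $n$,
$$\sum_m|\mu_m|\le1,\qquad \Big|\sum_m\nu_m-\Gamma\Big|\le1. \tag{9}$$

**Step 5: moments of the product.** The series of $(1-b)^{-q/2}(1-\bar b)^{-q/2}$ in $b,\bar b$ has nonnegative coefficients. For $|b|\le s$, its terms of degree at least two therefore sum in modulus to at most $(|b|/s)^2(1-s)^{-q}$. As $s\ge1/2$,
$$|1-b|^{-q}\le1+q\operatorname{Re}b+4(1-s)^{-q}|b|^2 .$$
Successive conditioning gives
$$\mathbb E\prod_m|1-b_m|^{-q}\exp\big(-q|\mu_m|-4(1-s)^{-q}\nu_m\big)\le1 .$$
Together with (8), (9) and Markov's inequality, this proves (4).

For real $b\in[-1,1]$,
$$1-\frac b2-\sqrt{1-b}=\frac{b^2}{2(1+\sqrt{1-b})^2}\ge\frac{b^2}{12}.$$
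So if $K$ is real,
$$\mathbb E\prod_m\sqrt{1-b_m}\,\exp\big(-|\mu_m|/2+\nu_m/12\big)\le1 .$$
This proves (5) in the same way, since $\sqrt{3/2}\,e^{7/12}<3$. ∎

## 5. Proof of Theorem 1

Rescale so that $\tau=1$. We may assume $\delta\le1/10$. Take $\gamma$ from Proposition 8 with $\delta/2$ in place of $\delta$, and put $c_0=\gamma/2$. Define
$$f(z)=\det(I-zPA)=\sum_{k<n}a_kz^k .$$
The zeros of $f$ are the reciprocals of the nonzero eigenvalues of $PA$. By Lemma 5, $\mathbb E|a_k|^2\le(n/(n-1))^k\le e$, so $\mathbb E|a_k|\le2$.

We have $f(z)=\Phi(K_z)$ with $K_z=zA+J/n$. Take $r=\theta|z|$. For $|z|\le1$, hypotheses (H1) and (H2) give
$$x(K_z)=|z|^2\sigma^2+\frac1n,\qquad S(K_z)\le n^{1+c_0}+1,\qquad H(K_z)\le8n^{1-\delta}+8n^{-2}.$$
Thus Proposition 8 applies whenever $|z|\le1-1/L$ with $2\le L\le n^{\gamma/2}$. In that range,
$$\Gamma\le\log L,\qquad \frac2{1-r}\le\begin{cases}2/(1-\theta),&\theta<1,\\ 2L,&\theta=1.\end{cases} \tag{10}$$

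### The upper bound

Put $L=4/\varepsilon_+$ and $u=n^{\gamma/100}$. For small $c$ and large $n$ we have $L^2\le\sqrt u$. By (10), we may also arrange that the exponential factor in (4) with $q=3$ is at most $u$. Indeed, its logarithm is $O_\theta(1+c\log n)$ if $\theta<1$, and $O((\log n)^{3/4}\log\log n)$ if $\theta=1$. Hence
$$\mathbb P(|f(z)|\le u^{-9})\le u^{-25}+8u^{-26}\qquad\text{for }|z|\le1-1/L. \tag{11}$$

On this disc, $|f'|\le M:=\sum_kk|a_k|(1-1/L)^{k-1}$, and $\mathbb EM\le2L^2$.

Suppose $\rho\ge1+\varepsilon_+$ and $M\le u$. Then $f$ has a zero $z_0$ with $|z_0|\le1-2/L$. The disc of radius $u^{-10}$ about $z_0$ lies in $\{|z|\le1-1/L\}$, and $|f|\le u^{-9}$ on it. So the set $\{|z|\le1-1/L:|f(z)|\le u^{-9}\}$ occupies a fraction at least $u^{-20}$ of the unit disc. By (11), Fubini's theorem and Markov's inequality,
$$\mathbb P(\rho\ge1+\varepsilon_+)\le\frac{2L^2}{u}+u^{20}\big(u^{-25}+8u^{-26}\big)\le n^{-c}.$$

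### The lower bound

Now $A$ is real and $\sigma=1$. Write $\varepsilon=\varepsilon_-$, and let
$$\mathcal E=\Big\{\rho\le1-\varepsilon,\ \sum_k|a_k|\le n^2\Big\}.$$
By Markov's inequality, $\mathbb P(\rho\le1-\varepsilon)\le\mathbb P(\mathcal E)+2/n$.

On $\mathcal E$, the function
$$g(z)=\log f(z)=-\sum_{k\ge1}\frac{p_k}{k}z^k,\qquad p_k=\operatorname{Tr}(PA)^k,$$
is analytic near the closed unit disc. It satisfies $g(0)=0$, and $\operatorname{Re}g\le2\log n$ on that disc.

On the unit circle, $2\log n-\operatorname{Re}g$ is nonnegative with mean $2\log n$, so each of its Fourier coefficients has modulus at most $2\log n$. This gives $|p_k|\le4k\log n$. We also have $|p_k|\le ne^{-\varepsilon k}$. Using the first bound for $k\le3\log n/\varepsilon$ and the second for larger $k$,
$$\sup_{|z|\le1}|g'(z)|\le\sum_k|p_k|\le C(\log n)^3/\varepsilon^2 .$$

Put
$$L_1=(\log n)^4/\varepsilon^2,\qquad L_2=n^{\gamma/2},\qquad z_i=1-1/L_i .$$
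For small $c$ we have $L_1\le L_2$. On $\mathcal E$, it follows that $|g(z_1)-g(z_2)|\le C/\log n$, and so $|f(z_1)|\le2|f(z_2)|$. With $t=n^{-\gamma/24}$,
$$\mathbb P(\mathcal E)\le\mathbb P(|f(z_2)|\ge t)+\mathbb P(|f(z_1)|\le2t). \tag{12}$$

At $z_2$ we have $\Gamma\ge\log(L_2/2)$. By (5), the first term in (12) is at most $n^{-\gamma/4}+4n^{-\gamma/48}$.

For the second term we use (4) and (10) with $L=L_1$.

* If $\theta<1$, take $q=1$. For small $c$, the term is at most
$$n^{-\gamma/4}+4t\exp\Big(1+\frac{8(\log L_1+1)}{1-\theta}\Big)\le n^{-\gamma/48}.$$
* If $\theta=1$, take $q=1/\log(2L_1)$, so that $(2L_1)^q=e$. For large $n$ we have $\log(2L_1)\le3c\sqrt{\log n}$. The term is then at most
$$n^{-\gamma/4}+C\exp\Big(\Big(33c-\frac{\gamma}{72c}\Big)\sqrt{\log n}\Big).$$

In both cases $\mathbb P(\mathcal E)+2/n\le\varepsilon$ for sufficiently small $c$ and large $n$. ∎

## 6. Proofs of the corollaries

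**Proof of Corollary 2.** Let $s$ be the vector of column sums of $Q$. Then $A=Q-\mathbf 1s^T/n$ and
$$\varrho^2-\sigma^2=\|s\|^2/n^2\le n^{c_1-1}.$$
So $0\le\varrho-\sigma\le n^{2c_1-1}$, and $\sigma\ge n^{-c_1}/2$ for small $c_1$.

The Schur test gives $\|A\|_{op}^2\le\|Q\|_{op}^2\le n^{c_1}$. Hence
$$\operatorname{Tr}(A^*A)^2\le n^{1+c_1}\sigma^2\le4n^{1+3c_1}\sigma^4 .$$
Outside the exceptional columns, $|A_{kl}|\le\max(Q_{kl},s_l/n)\le\varrho$. In an exceptional column, $\sum_kA_{kl}^4\le\sum_k|A_{kl}|\le2n^{c_1}$. Therefore
$$\sum_{k,l}(|A_{kl}|-\sigma)_+^4\le n^{8c_1-2}+2n^{1-\delta+c_1}.$$
For small $c_1$, Theorem 1 applies with $\tau=\sigma$, $\theta=1$ and exponent $\delta/2$. ∎

**The configuration model.** Take degrees $1\le d_y^+\le\Delta$ and $d_y^-\le\Delta$ on $n$ vertices $y$, with $N$ edges in total. Define an $N\times N$ matrix $Q$ whose rows are indexed by incoming half-edges and whose columns are indexed by outgoing half-edges. Its entry is $1/d_y^+$ when both half-edges are at the same vertex $y$, and zero otherwise.

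The transition matrix of the random walk on the configuration model has the same nonzero eigenvalues as $PQ$, since the two are products of the same two rectangular matrices in opposite orders. The matrix $Q$ is stochastic, its column sums are at most $\Delta$, and
$$\varrho^2=\frac1N\sum_y\frac{d_y^-}{d_y^+}\ge\frac1\Delta .$$
So Corollary 2 applies whenever $\Delta\le n^{c_1}$ and $\varrho\min_yd_y^+\ge1$. The latter condition is also assumed in [BZ].

In the remaining models $Q$ is random and has the same law as $PQ$, with $P$ independent of $Q$. We apply Theorem 1 conditionally on $Q$, with $\tau=\sigma$.

**Proof of Corollary 3.** Replacing $Q$ by $J-Q$ negates the nontrivial eigenvalues, so we may assume $d\le n/2$. Then $A=Q-dJ/n$ and $\sigma^2=d(1-d/n)$. Moreover
$$|A_{kl}|\le1-d/n\le\sigma/\sqrt2 .$$
Thus (H2) holds with $\theta=1/\sqrt2$ and $\delta=1$.

For (H1), use $\operatorname{Tr}(A^*A)^2\le n\sigma^2\|A\|_{op}^2$. If $d\le n^{c_0}/2$, the bound $\|A\|_{op}\le d$ suffices. Otherwise we use [TY, Theorem B]: for fixed $a>0$, large $n$ and $n^a\le d\le n/2$, the second singular value of $Q$ is at most $C_a\sqrt d$ with probability at least $1-1/n$. That singular value is $\|A\|_{op}$, so (H1) follows.

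Now let $Q=\sum_{p=1}^dP_p$, so that $A=\sum_p(P_p-J/n)$. Then
$$\|A\|^2=d(n-1)+2\sum_{p<p'}\big(\operatorname{Tr}P_p^TP_{p'}-1\big).$$
The summands are centered and uncorrelated, with variance one. So $\sigma^2=d(1+O(n^{-1/2}))$ with probability $1-O(1/n)$, and on this event $3\sigma/4\ge1$.

In the expansion of $\mathbb E\operatorname{Tr}(A^TA)^2$, a term vanishes if some index $p$ occurs exactly once. At most $3d^2$ terms remain, and each is at most $n$.

Each $Q_{kl}$ is binomial with parameters $d$ and $1/n$. If $d\ge n^{1/10}$, then $\mathbb E\sum A_{kl}^4\le nd+3d^2\le4n^{9/10}d^2$. If $d<n^{1/10}$, then
$$\mathbb E\sum_{k,l}(|A_{kl}|-1)_+^4\le d^2\,\mathbb E\sum_{k,l}Q_{kl}(Q_{kl}-1)\le d^4\le n^{1/5}d^2 .$$
By Markov's inequality, (H1) and (H2) hold with $\theta=3/4$ and $\delta=1/20$, outside an event of polynomially small probability. ∎

**Proof of Corollary 4.** Here $A=Q-J/n$. Both laws are invariant under row and column permutations. We claim that both satisfy
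$$n^2\,\mathbb EA_{11}^2\to1,\qquad \mathbb EQ_{11}^4=O(n^{-4}), \tag{13}$$
and, for smooth real functions $\varphi$,
$$\operatorname{Var}\varphi(Q)\le\frac{C\log n}{n^2}\,\mathbb E\sum_{k,l}(1+nQ_{kl})\,|\partial_{kl}\varphi|^2. \tag{14}$$

In the unitary model, $Q_{11}$ has the Beta$(1,n-1)$ law, which gives (13). Haar measure satisfies a Poincaré inequality with constant $C/n$ for the Frobenius metric [M, Chapter 5]. The chain rule then gives (14).

On the Birkhoff polytope, $nQ_{11}$ converges in law to a standard exponential variable [CDS, Theorem 1]. It is nonnegative and log-concave with mean one, so each of its moments is bounded in $n$. This gives (13). The matrices with zero row and column sums form an irreducible representation of the group of row and column permutations. The covariance of $A$ on this space is therefore the scalar $\mathbb E\|A\|^2/(n-1)^2\sim n^{-2}$. Now (14) follows from Klartag's theorem [K] that an isotropic log-concave measure on $\mathbb R^N$ has Poincaré constant at most $C\log N$.

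From (13), (14) and Hölder's inequality,
$$\mathbb E\|A\|^2\to1,\qquad \operatorname{Var}\|A\|^2=O\Big(\frac{\log n}{n^2}\Big),\qquad \operatorname{Var}(AA^T)_{kl}=O\Big(\frac{\log n}{n^3}\Big).$$
In particular $n\sigma^2\to1$ in probability. By symmetry,
$$\mathbb EAA^T=\frac{\mathbb E\|A\|^2}{n-1}\,(I-J/n).$$
Hence $\mathbb E\operatorname{Tr}(AA^T)^2=O(\log n/n)$. Also $\mathbb E\sum A_{kl}^4=O(n^{-2})$ by (13). So (H1) and (H2) hold with $\delta=\theta=1/2$ with probability tending to one, and Theorem 1 applies. ∎
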